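\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\tw}{tw}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}

\title{A converse to the stepping-up lemma and\\ the universality of semi-linear Ramsey numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

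\begin{document}
\maketitle
\sloppy

\begin{abstract}
A \emph{step-up} is a hypergraph on $\{0,1\}^D$ whose edges are determined by the coordinates in which consecutive vertices first differ. Step-ups underlie the tower-type lower bounds for semi-algebraic Ramsey numbers. We prove that they are unavoidable: for every $r$, every $r$-uniform hypergraph of bounded VC-dimension on $N$ vertices contains an induced step-up on $2^{(\log N)^{\Omega(1)}}$ vertices. This applies to all semi-algebraic hypergraphs of bounded complexity. It follows that the Ramsey function of every ternary semi-algebraic relation is either at most quasi-polynomial or exponential, and that a conjecture of Jin and Tomon holds.

In higher uniformity, we show that semi-algebraic Ramsey numbers are as hard to determine as the classical ones. For every class of hypergraphs defined by finitely many forbidden induced subhypergraphs, with Ramsey function $R$, there is a relation given by linear inequalities on the real line whose asymmetric Ramsey number at $R(m)^m$ is $2^{R(m)^{\Theta(1)}}$.
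\end{abstract}

\noindent\textbf{AMS Subject Classification.} 05D10

\noindent\textbf{Keywords.} Ramsey theory, hypergraphs, semi-algebraic, VC-dimension, stepping-up

\section{Introduction}

Let $R_r(s,n)$ be the least number of vertices that forces an $r$-uniform hypergraph to have a clique of size $s$ or an independent set of size $n$, and put $R_r(n)=R_r(n,n)$. Write $\tw_1(x)=x$ and $\tw_{k+1}(x)=2^{\tw_k(x)}$. For $r\geq 3$, the bounds of Erd\H{o}s and Rado \cite{ER} and Erd\H{o}s, Hajnal, and Rado \cite{EHR} place $R_r(n)$ between $\tw_{r-1}(\Omega(n^2))$ and $\tw_r(O(n))$. For $r\geq 4$, the lower bound comes from the stepping-up lemma of Erd\H{o}s and Hajnal (see \cite{GRS}).

Many hypergraphs in geometry are \emph{semi-algebraic}: the vertices are points, and the edges are decided by the signs of a few polynomials. Let $R_r^{\mathbf t}(s,n)$ and $R_r^{\mathbf t}(n)$ be the Ramsey numbers restricted to such hypergraphs of a fixed complexity $\mathbf t$ (see the Preliminaries). For graphs, they are polynomial by a theorem of Alon, Pach, Pinchasi, Radoi\v{c}i\'c, and Sharir \cite{APPRS}. Conlon, Fox, Pach, Sudakov, and Suk \cite{CFPSS} proved $R_r^{\mathbf t}(n)\leq\tw_{r-1}(n^{O(1)})$, and matched the height of this tower by stepping up; see also \cite{EMRS}. The upper bound extends to distal structures \cite{CST} and to bounded VC-dimension \cite{NSS}. The height of the tower can be bounded independently of $r$ if the points lie on a line (Bukh and Matou\v{s}ek \cite{BM}), if the polynomials are linear (Jin and Tomon \cite{JT}), or if they have bounded degree (Adibelli and Tomon \cite{AT}).

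These results concern the worst relation of a given complexity. A geometric problem comes with one particular relation, and it is natural to ask what makes the Ramsey function of that relation large, and how it can grow. We show that stepping up is essentially the only mechanism, and that the resulting growth rates encode the whole classical theory.

\subsection{A converse to the stepping-up lemma}

Order $\{0,1\}^D$ lexicographically by $\prec$, and let $\delta(x,y)$ be the first coordinate in which $x$ and $y$ differ. The \emph{shape} of an increasing tuple $x_1\prec\dots\prec x_r$ is the sequence
$$(\delta(x_1,x_2),\dots,\delta(x_{r-1},x_r)).$$
A coloring of the $r$-tuples of $\{0,1\}^D$ is a \emph{step-up of depth $D$} if the color of an increasing tuple depends only on its shape. Thus a step-up is given by an $(r-1)$-ary function on the set $[D]$ of \emph{levels}. Our first main result finds a large step-up in every coloring of small VC-dimension.

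\begin{theorem}\label{thm:main}
For every $r\geq 2$ there exists $C=C(r)$ such that the following holds for all $q,d,D\geq 2$. Let $V$ be an ordered set of size at least $2^{(qdD)^C}$, and let $\chi:V^r\to[q]$ have VC-dimension at most $d$. Then $V$ contains an order-preserving copy of $\{0,1\}^D$ on which $\chi$ is a step-up.
\end{theorem}

For fixed $q$ and $d$, this step-up has $2^{(\log N)^{\Omega(1)}}$ vertices, where $N=|V|$. In comparison, the largest \emph{homogeneous} set (clique or independent set) may be as small as an iterated logarithm of $N$. A random hypergraph has no step-up on more than $O(\log N)$ vertices, so some assumption on $\chi$ is needed. Also, for $r=4$ the depth cannot be raised above $(\log N)^{1/2+o(1)}$, see Claim \ref{claim:sharp}.

For graphs, step-ups are cographs, and large cographs in graphs with a forbidden induced subgraph were found by Erd\H{o}s and Hajnal \cite{EH}. For hypergraphs, the closest earlier statements we know are Milliken's tree theorem \cite{Mil} and an infinite partition theorem of Shelah \cite{Sh}. They produce tree-like substructures in arbitrary colorings, but the finite form of Milliken's theorem contains Ramsey's theorem, so its bounds are at least of tower type.

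Theorem \ref{thm:main} reduces a Ramsey problem to a problem about levels. For a hereditary class $\cC$ of ordered $r$-uniform hypergraphs, let $R_\cC(n)$ be the least $N$ such that every $N$-vertex member has a homogeneous set of size $n$. Call a set $I$ of levels of a step-up \emph{uniform} if all shapes with entries in $I$ have the same color. Let $\rho_\cC(m)$ be the least $D$ such that every step-up of depth $D$ in $\cC$ has a uniform set of $m$ levels, with $\rho_\cC(m)=\infty$ if there is no such $D$.

\begin{corollary}\label{cor:transfer}
Let $\cC$ be a hereditary class of ordered $r$-uniform hypergraphs of bounded VC-dimension. There exists $C$ such that for all $D\geq m\geq 2$,
$$R_\cC(D^m)>2^{D-1}\ \text{ if }D\leq\rho_\cC(m),\qquad R_\cC(2^m)\leq 2^{D^C}\ \text{ if }D\geq\rho_\cC(m).$$
In particular, $R_\cC$ is at most quasi-polynomial if and only if $\rho_\cC$ is at most polynomial.
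\end{corollary}

For $r=3$, this leads to a dichotomy with a single obstruction. Let $\Gamma_k$ be the hypergraph on $\{0,1\}^k$ in which $x\prec y\prec z$ is an edge if $\delta(x,y)<\delta(y,z)$. Its clique and independence numbers are both $k+1$.

\begin{theorem}\label{thm:triples}
For every $d$ there exists $C$ such that for every $k\geq 2$, every ordered $3$-uniform hypergraph of VC-dimension at most $d$ on at least $2^{k^C}$ vertices contains a homogeneous set of size $2^k$, or an induced copy of $\Gamma_k$ or of its complement.

Consequently, a hereditary class $\cC$ of such hypergraphs satisfies either $R_\cC(n)\leq 2^{(\log n)^{O(1)}}$, or $R_\cC(n)>2^{n-2}$ for every $n\geq 3$.
\end{theorem}

Jin and Tomon \cite{JT} used a step-up to show that $R_3^{\mathbf t}(4,n)$ can be superpolynomial, and conjectured that $R_3^{\mathbf t}(s,n)$ is at most quasi-polynomial for fixed $s$. Suk \cite{Suk} had proved the upper bound $2^{2^{(\log n)^{1/2+o(1)}}}$. Taking $k=\max\{s,\lceil\log n\rceil\}$ in Theorem \ref{thm:triples} gives $R_3^{\mathbf t}(s,n)\leq 2^{(s+\log n)^{O(1)}}$, which confirms the conjecture.

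\subsection{Semi-linear hypergraphs}

One might hope that the levels of a semi-algebraic step-up again carry a semi-algebraic structure, so that Theorem \ref{thm:main} could be iterated. This fails: the levels can carry an \emph{arbitrary} hypergraph, even if the vertices are real numbers and all inequalities are linear.

Following \cite{BM,JT}, a \emph{description} $\Lambda$ consists of finitely many polynomials and a rule that decides edges from their signs. We write $R_r^\Lambda(s,n)$ for the Ramsey number of the $r$-uniform hypergraphs with description $\Lambda$. Our second main result shows that these functions are universal.

\begin{theorem}\label{thm:universal}
Let $k\geq 2$, and let $\cG$ be a class of ordered $k$-uniform hypergraphs defined by finitely many (possibly no) forbidden induced subhypergraphs. There exist $r$, $C$, and a description $\Lambda$ consisting of linear functions of $r$ real variables such that for every sufficiently large $m$ and every $D\geq m$,
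$$R_r^\Lambda(r+1,D^m)>2^{D-1}\ \text{ if }D\leq R_\cG(m),\qquad R_r^\Lambda(r+1,D^m)\leq 2^{D^C}\ \text{ if }D\geq R_\cG(m).$$
\end{theorem}

By \cite{JT}, semi-linear Ramsey functions are at most exponential in a power of $n$. Nevertheless, each classical Ramsey function, whatever its tower height, is encoded by one of them. Here are three instances. The first two show that the dichotomy of Theorem \ref{thm:triples} does not hold in all uniformities.

\begin{corollary}\label{cor:examples}
For each of the following statements there is a semi-linear description $\Lambda$ on the real line for which it holds, where $W(n)=\log\log R_r^\Lambda(r+1,n)$.
\begin{enumerate}
\item[(a)] $W(n)=\Theta((\log\log n)^2)$.
\item[(b)] $W(n)=\Theta(\sqrt{\log n\log\log n})$.
\item[(c)] We have $R_3(m)\leq 2^{m^{O(1)}}$ if and only if $W(n)\leq(\log n)^{1-\Omega(1)}$.
\end{enumerate}
\end{corollary}

\textbf{Organization.} The next subsection collects definitions and tools. Section \ref{sect:stepup} contains the proofs of Theorem \ref{thm:main}, Corollary \ref{cor:transfer}, and Theorem \ref{thm:triples}. Theorem \ref{thm:universal} and Corollary \ref{cor:examples} are proved in Section \ref{sect:linear}, and Section \ref{sect:remarks} lists open problems.

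\subsection{Preliminaries}

Logarithms are to base $2$. Vertex sets are ordered, and copies respect the order. For a sequence $x$, we write $x(i)$ for its $i$-th entry and $x|_\ell$ for its prefix of length $\ell$. If $x\prec y\prec z$, then $\delta(x,y)\neq\delta(y,z)$, and $\delta(x,z)$ is the smaller of these two numbers. In particular, the minimum of a shape is attained only once.

A coloring $\chi:V^r\to[q]$ has \emph{VC-dimension at most $d$} if for every $I\subset[r]$ and every color $c$, the set system
$$\big\{\{a\in V^I:\chi(a,b)=c\}\ :\ b\in V^{[r]\setminus I}\big\}$$
shatters no set of size $d+1$. Replacing $I$ by its complement shows that the dual set systems also have VC-dimension at most $d$. We view a hypergraph as the $2$-coloring that records whether the entries of a tuple form an edge.

A hypergraph is \emph{semi-algebraic of complexity $\mathbf t=(t_1,t_2,t_3)$} if its vertices can be assigned points of $\mathbb R^{t_1}$ so that the signs of $t_3$ polynomials of degree at most $t_2$ decide which increasing $r$-tuples are edges. It is \emph{semi-linear} if $t_2=1$. Its VC-dimension is bounded in terms of $r$ and $\mathbf t$. To see this, add the position of each vertex as an extra coordinate, and use the standard bound on the number of sign patterns of polynomials \cite{Mat}.

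We use two facts about a set system of VC-dimension at most $d$. By the Sauer--Shelah lemma (see \cite{Mat}), it has at most $(M+1)^d$ traces on any $M$ points. By Haussler's packing lemma \cite{Hau}, for any probability measure, a subfamily whose pairwise symmetric differences have measure more than $\eps$ has at most $e(d+1)(2e/\eps)^d$ members.

\begin{definition}
A \emph{subtree of depth $D$} of $\{0,1\}^L$ with \emph{levels} $\ell_1<\dots<\ell_D$ is an order-preserving map $\phi:\{0,1\}^D\to\{0,1\}^L$ such that $\delta(\phi(s),\phi(s'))=\ell_{\delta(s,s')}$ for all $s\neq s'$. We identify $\phi$ with its image. For $S\subset\{0,1\}^L$, let $\cL(S)$ be the family of level sets of the subtrees contained in $S$.
\end{definition}

A subtree of a subtree is a subtree, and $\cL(S)$ is closed under taking subsets. Part (a) of the next lemma is a form of the order-shattering theorem of Anstee, R\'onyai, and Sali \cite{ARS}; see also \cite{PST}.

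\begin{lemma}\label{lemma:levels}
(a) For every $S\subset\{0,1\}^L$, we have $|\cL(S)|\geq|S|$.

(b) If $S$ is the set of characteristic vectors of a family $\mathcal F$ closed under taking subsets, then $\cL(S)\subset\mathcal F$.
\end{lemma}

\begin{proof}
For (a), split $S$ into $S_0$ and $S_1$ according to the first coordinate. Then $\cL(S)$ contains $\cL(S_0)\cup\cL(S_1)$, and also $\{1\}\cup I$ for every $I\in\cL(S_0)\cap\cL(S_1)$. Hence $|\cL(S)|\geq|\cL(S_0)|+|\cL(S_1)|$, and we are done by induction on $L$. For (b), note that the last element of a subtree has entry $1$ at each of its levels.
\end{proof}

\section{Finding step-ups}\label{sect:stepup}

We prove Theorem \ref{thm:main} in the following stronger form. To deduce it, identify $2^L$ elements of $V$ with $\{0,1\}^L$ in the order-preserving way.

\begin{theorem}\label{thm:tree}
For every $r\geq 2$ there exists $C$ such that the following holds. If $q,d,D\geq 2$, $L\geq(qdD)^C$, and $\chi$ is a $q$-coloring of the $r$-tuples of $\{0,1\}^L$ of VC-dimension at most $d$, then $\chi$ is a step-up on some subtree of depth $D$.
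\end{theorem}

Let us outline the proof. It has $r$ rounds, each of which passes to a subtree of polynomially smaller depth. After $t$ rounds, the color of a tuple depends only on its shape and on the coordinates up to the $t$-th largest entry of the shape.

In one round, we fix the levels in advance and grow the subtree from the root. Before each branching, we move into a random cell of a partition that approximately decides all colors involving the later levels. The danger is that such a cell may already determine the coordinate at which we intend to branch. However, the relevant sets can be approximated by a partition that has small entropy and does not depend on this coordinate, so a random level is unlikely to be harmed. The use of the packing lemma to build small partitions goes back to Lov\'asz and Szegedy \cite{LS} and Fox, Pach, and Suk \cite{FPS}.

Throughout Sections \ref{sect:tests}--\ref{sect:proof}, $\Omega=\{0,1\}^L$, the coloring $\chi$ is as in Theorem \ref{thm:tree}, and implicit constants depend only on $r$.

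\subsection{Tests}\label{sect:tests}

By a \emph{shape} we now mean the shape of an increasing $a$-tuple in $\Omega$ with $1\leq a\leq r$, and we call $a$ its \emph{size}. For $a=1$ this is the empty sequence, whose minimum is defined to be $L+1$. At most $D^r$ shapes have all their entries in a given set of size at most $D$.

For a shape $\tau$ and $y\in\Omega$, let $e_\tau(y)$ be the lexicographically first increasing tuple of shape $\tau$ all of whose entries start with $y|_{\min\tau-1}$. Note that $e_\tau(y)$ depends only on $y|_{\min\tau-1}$, and that $e_\tau(y)=y$ if $\tau$ is empty. A \emph{$\tau$-test} is a set of the form
$$\{y\in\Omega:\chi(\mathbf u,e_\tau(y),\mathbf w)=c\},$$
where $c$ is a color, and $\mathbf u,\mathbf w$ are possibly empty tuples such that the total length is $r$.

\begin{lemma}\label{lemma:net}
There exists $\kappa=O(qd^2)$ such that for every nonempty $P\subset\Omega$, every shape $\tau$, and every $0<\eps\leq 1/2$, there is a family $\cN(P,\tau,\eps)$ of at most $\eps^{-\kappa}$ $\tau$-tests with the following properties.
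\begin{enumerate}
\item[(a)] For every $\tau$-test $T$, some $T'\in\cN(P,\tau,\eps)$ satisfies $|(T\triangle T')\cap P|\leq\eps|P|$.
\item[(b)] The members of $\cN(P,\tau,\eps)$ cut $\Omega$ into at most $\eps^{-\kappa}$ atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
Sort the $\tau$-tests into at most $rq$ types according to $c$ and the length of $\mathbf u$. The tests of one type form a set system whose VC-dimension and dual VC-dimension are at most $d$. Take a maximal subfamily with pairwise distances more than $\eps$ in the uniform measure on $P$. It has $M=\eps^{-O(d)}$ members by the packing lemma, and at most $(M+1)^d$ atoms by the Sauer--Shelah lemma. The union of these subfamilies over all types is as required.
\end{proof}

We fix these families once and for all, together with a numbering of their atoms.

\subsection{Choosing the levels}

Let $\eps=2^{-C_1(D+q)}$, where $C_1=C_1(r)$ is a large constant. Given levels $0=\ell_0<\ell_1<\dots<\ell_D\leq L$, define partitions of $\Omega$ as follows. Start with $\cP_0=\{\Omega\}$, and for $j=0,\dots,D-1$ do the following.
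\begin{enumerate}
\item Obtain $\cQ_j$ by cutting each $P\in\cP_j$ with all tests in $\cN(P,\tau,\eps)$, for all shapes $\tau$ with entries in $\{\ell_{j+1},\dots,\ell_D\}$, including the empty shape.
\item Obtain $\cR_{j+1}$ by refining $\cQ_j$ according to $y|_{\ell_{j+1}-1}$.
\item Obtain $\cP_{j+1}$ by splitting each part of $\cR_{j+1}$ according to $y(\ell_{j+1})$.
\end{enumerate}
A part of $\cR_j$ is \emph{balanced} if each of the two values of $y(\ell_j)$ occurs on at least a third of it. An element of $\Omega$ is \emph{good} if its parts in $\cR_1,\dots,\cR_D$ are all balanced.

\begin{lemma}\label{lemma:balanced}
There exists $C_2=C_2(r)$ such that if $L\geq(qdD)^{C_2}$, then for some choice of the levels, at least half of the elements of $\Omega$ are good.
\end{lemma}

\begin{proof}
Set
$$A=\eps^{-\kappa D^r},\qquad\theta=\frac1{24D},\qquad\eta=\frac{\theta\,\eps^{\kappa}}{D^{r+1}A^D},\qquad K=\kappa D^{r+1}\log(1/\eta),\qquad b=\lceil288D^2K\rceil.$$
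Then $b\leq(qdD)^{O(1)}$, so we may assume $L\geq bD$. Let $B_1,\dots,B_D$ be consecutive intervals of length $b$ in $[L]$, and choose $\ell_j\in B_j$ uniformly and independently. Let $\beta_j$ be the fraction of $\Omega$ covered by unbalanced parts of $\cR_j$. It suffices to show that $\mathbb E\beta_j\leq 1/(2D)$ for every $j\in[D]$.

Fix $j$, and fix $\ell_i$ for all $i\neq j$. Call a shape \emph{late} if its entries are in $\{\ell_{j+1},\dots,\ell_D\}$. Let $[w]$ be the set of elements of $\Omega$ with prefix $w$. For $y\in\Omega$, let $Z(y)$ list, for every $0\leq i<j$ and every late $\tau$, the number of the atom of $\cN([y|_{\ell_i}],\tau,\eta)$ containing $y$. The function $Z$ takes at most $2^K$ values, and it does not depend on the choice of $\ell_j$.

\begin{claim}\label{claim:predict}
For every $\ell_j\in B_j$ there exists $E\subset\Omega$ with $|E|\leq\theta|\Omega|$ such that for $y\notin E$, the part of $\cR_j$ containing $y$ is determined by $y|_{\ell_j-1}$ and $Z(y)$.
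\end{claim}

\begin{proof}
Step 1 cuts each part into at most $A$ pieces. Hence, by induction on $i$, if $w$ has length $\ell_i$, then $[w]$ is the union of at most $A^i$ parts of $\cP_i$. Consider $0\leq i<j$, such a $w$, a part $P\in\cP_i$ inside $[w]$, a late shape $\tau$, and a test $T\in\cN(P,\tau,\eps)$. Choose $T'\in\cN([w],\tau,\eta)$ with $|(T\triangle T')\cap[w]|\leq\eta|[w]|$. Let $E$ be the union of all these sets $(T\triangle T')\cap[w]$. Then
$$|E|\leq D\cdot A^D\cdot D^r\cdot\eps^{-\kappa}\cdot\eta|\Omega|=\theta|\Omega|.$$

Let $y,y'\notin E$ satisfy $y|_{\ell_j-1}=y'|_{\ell_j-1}$ and $Z(y)=Z(y')$. Suppose that they lie in the same part $P$ of $\cP_i$, where $i<j$, and let $T\in\cN(P,\tau,\eps)$ be one of the tests that cut $P$. If $\tau$ is not late, then $\min\tau\leq\ell_j$, so membership in $T$ is determined by the first $\ell_j-1$ coordinates. If $\tau$ is late, then $T$ agrees with $T'$ at $y$ and $y'$, and $T'$ does not separate them as $Z(y)=Z(y')$. Thus $y$ and $y'$ lie in the same part of $\cQ_i$. Therefore, they lie in the same part of $\cR_{i+1}$, and also of $\cP_{i+1}$ if $i+1<j$. The claim follows by induction on $i$.
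\end{proof}

Now let $y$ be a uniformly random element of $\Omega$, and write $\mathbb H$ for entropy. Put
$$I_\ell=1-\mathbb H\big(y(\ell)\ \big|\ y|_{\ell-1},Z(y)\big).$$
By the chain rule, $\sum_{\ell=1}^LI_\ell=L-\mathbb H(y\mid Z(y))\leq K$.

Let $\ell=\ell_j$. Guessing $y(\ell)$ to be the majority value on the part of $\cR_j$ containing $y$ succeeds with probability at least $1/2+\beta_j/6$. By Claim \ref{claim:predict}, some guess based only on $y|_{\ell-1}$ and $Z(y)$ succeeds with probability at least $1/2+\beta_j/6-\theta$. The binary entropy function is at most $1-2\gamma^2$ at $1/2+\gamma$, so Fano's inequality gives $\beta_j/6-\theta\leq\sqrt{I_\ell/2}$. Averaging over $\ell\in B_j$ and using concavity, we get
$$\mathbb E\beta_j\leq6\theta+6\sqrt{\frac K{2b}}\leq\frac1{2D}.\qedhere$$
\end{proof}

\subsection{A random subtree}

\begin{lemma}\label{lemma:random}
Let $\ell_1<\dots<\ell_D$ be given by Lemma \ref{lemma:balanced}. There exist $S\subset\{0,1\}^D$ with $|S|\geq\frac14(3/2)^D$ and an order-preserving map $\phi:S\to\Omega$ such that $\delta(\phi(s),\phi(s'))=\ell_{\delta(s,s')}$ for all distinct $s,s'\in S$, and the following holds.
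\begin{enumerate}
\item[($*$)] Let $0\leq j\leq D$, let $\tau_1,\dots,\tau_p$ be shapes of total size $r$ with entries in $\{\ell_{j+1},\dots,\ell_D\}$, and let $s_1,\dots,s_p\in S$ have pairwise distinct prefixes of length $j$. Then
$$\chi\big(e_{\tau_1}(\phi(s_1)),\dots,e_{\tau_p}(\phi(s_p))\big)$$
does not change if some $s_i$ is replaced by any $s_i'\in S$ with $s_i'|_j=s_i|_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We assign parts $P_z\in\cP_j$ to some of the sequences $z\in\{0,1\}^j$, making all random choices independently. The empty sequence is assigned $\Omega$. Suppose that $j<D$ and $P_z$ is defined. Let $R_z$ be the part of $\cR_{j+1}$ containing a uniformly random element of $P_z$. If $R_z$ is balanced, let $P_{z0}$ and $P_{z1}$ be its subsets on which coordinate $\ell_{j+1}$ is $0$ and $1$, respectively. Otherwise, nothing is assigned to the extensions of $z$. Let $S$ be the set of $s\in\{0,1\}^D$ for which $P_s$ is defined, and let $\phi(s)$ be a uniformly random element of $P_s$. By construction, $\phi$ preserves the order and $\delta(\phi(s),\phi(s'))=\ell_{\delta(s,s')}$.

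Let $y\in\Omega$, and let $P^j$ and $R^j$ be its parts in $\cP_j$ and $\cR_j$. The event $\phi(s)=y$ can only occur if $y$ is good and $s=(y(\ell_1),\dots,y(\ell_D))$. In that case, its probability is
$$\frac{|R^1|}{|P^0|}\cdots\frac{|R^D|}{|P^{D-1}|}\cdot\frac1{|P^D|}=\frac1{|\Omega|}\prod_{j=1}^D\frac{|R^j|}{|P^j|}.$$
Each factor of the last product lies between $3/2$ and $3$. Hence $\mathbb E|S|\geq\frac12(3/2)^D$. The same calculation shows that if $s$ extends $z$, then
\begin{equation}\label{eq:density}
\mathbb P\big(s\in S\text{ and }\phi(s)=y\ \big|\ P_z\big)\leq 3^D/|P_z|\qquad\text{for every }y\in P_z.
\end{equation}

Condition ($*$) is trivial for $j=D$. Fix $j<D$, the shapes, and sequences $s_1,\dots,s_p,s_i'\in\{0,1\}^D$ with prefixes as in ($*$), and put $z=s_i|_j$. Reveal the parts assigned to all sequences of length $j$, and all later choices except those made for $z$ and its extensions. We may assume that $P_z$ is defined and that $s_a\in S$ for $a\neq i$. The points $\phi(s_a)$ with $a\neq i$ are now fixed, so the color in ($*$), as a function of $\phi(s_i)$, partitions $\Omega$ into $\tau_i$-tests $T_1,\dots,T_q$. Let $T_c'\in\cN(P_z,\tau_i,\eps)$ approximate $T_c$ as in Lemma \ref{lemma:net}(a).

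If $s_i,s_i'\in S$, then $\phi(s_i)$ and $\phi(s_i')$ both lie in $R_z$, so no $T_c'$ separates them. Therefore, the two colors agree unless one of these points is in $\bigcup_c(T_c\triangle T_c')$. The revealed choices do not affect (\ref{eq:density}), so this has probability at most $2q3^D\eps$.

There are $2^{O(D)}$ instances of ($*$). Thus, if $C_1$ is large enough, ($*$) fails with probability at most $2^{-D}/4$. As $|S|\leq2^D$, some outcome satisfies ($*$) and has $|S|\geq\frac12(3/2)^D-\frac14\geq\frac14(3/2)^D$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sect:proof}

For an increasing $r$-tuple $\mathbf x$ and $t\geq1$, let $v_t(\mathbf x)$ be the $t$-th largest distinct entry of its shape, or $0$ if there are fewer than $t$ distinct entries. Let $v_0(\mathbf x)$ be the depth of the ambient tree.

\begin{definition}
A coloring is \emph{$t$-settled} if the color of an increasing tuple $\mathbf x=(x_1,\dots,x_r)$ is determined by its shape and the prefixes $x_i|_{v_t(\mathbf x)}$ for $i\in[r]$.
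\end{definition}

Every coloring is $0$-settled, and an $r$-settled coloring is a step-up. Being $t$-settled is inherited by subtrees, as is the bound on the VC-dimension. Therefore, Theorem \ref{thm:tree} follows from $r$ applications of the next lemma.

\begin{lemma}\label{lemma:round}
There exists $C_3=C_3(r)$ such that if $\chi$ is $t$-settled and $L\geq(qdD')^{C_3}$, where $D'\geq2$, then $\chi$ is $(t+1)$-settled on some subtree of depth $D'$.
\end{lemma}

\begin{proof}
Apply Lemmas \ref{lemma:balanced} and \ref{lemma:random} with $D=10D'$. Let $\mathbf s$ be an increasing $r$-tuple in $S$, and put $\mathbf x=\phi(\mathbf s)$ and $j=v_{t+1}(\mathbf s)$. Group the entries of $\mathbf s$ into $p$ consecutive blocks according to their prefixes of length $j$. Let $s_i$ be the first entry of the $i$-th block, and let $\tau_i$ be the shape of the image of this block. Set
$$\mathbf x'=\big(e_{\tau_1}(\phi(s_1)),\dots,e_{\tau_p}(\phi(s_p))\big).$$

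We show that $\chi(\mathbf x)=\chi(\mathbf x')$. Blocks of size one are the same in the two tuples, and if $t=0$, then there are no other blocks. In a larger block, corresponding entries of $\mathbf x$ and $\mathbf x'$ agree before coordinate $\min\tau_i$. They also agree at this coordinate, since the bits there are determined by $\tau_i$. We have $\min\tau_i>\ell_j$, so $\mathbf x'$ is increasing and has the same shape as $\mathbf x$. Also, $\min\tau_i$ is an entry of this shape exceeding $\ell_j=v_{t+1}(\mathbf x)$, so $\min\tau_i\geq v_t(\mathbf x)$. As $\chi$ is $t$-settled, the two colors are equal.

By ($*$), applied to one block at a time, $\chi(\mathbf x')$ depends only on the shape of $\mathbf s$ and the prefixes $s_i|_j$. Hence, $\chi\circ\phi$ is $(t+1)$-settled on every subtree contained in $S$. Finally, as $D\geq20$,
$$\sum_{i<D/10}\binom Di\leq2^{0.47D}<\frac14\Big(\frac32\Big)^D\leq|S|,$$
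so $S$ contains a subtree of depth $D'$ by Lemma \ref{lemma:levels}(a).
\end{proof}

\subsection{Consequences --- Proofs of Corollary \ref{cor:transfer} and Theorem \ref{thm:triples}}

\begin{proof}[Proof of Corollary \ref{cor:transfer}]
If $D\leq\rho_\cC(m)$, then $\cC$ contains a step-up of depth $D-1$ with no uniform set of $m$ levels. Let $S$ be a homogeneous set in it. A subtree with level set $I$ realizes every shape with entries in $I$, so all members of $\cL(S)$ are uniform. By Lemma \ref{lemma:levels}(a), $|S|\leq\sum_{i<m}\binom{D-1}i\leq D^{m-1}$.

If $D\geq\rho_\cC(m)$, then by Theorem \ref{thm:main}, every member of $\cC$ with at least $2^{D^C}$ vertices contains a step-up of depth $D$, which has a uniform set of $m$ levels. A subtree with these levels is a homogeneous set of size $2^m$. The last assertion follows by taking $D$ to be a suitable power of $m$ in the two inequalities.
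\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:triples}]
By Theorem \ref{thm:main}, we may assume that the hypergraph is a step-up of depth $D=k^{C'}$, where $C'=C'(d)$ is a large integer. Define two graphs on $[D]$: a pair $i<j$ is an edge of $G^+$ if triples of shape $(i,j)$ are edges, and it is an edge of $G^-$ if triples of shape $(j,i)$ are edges.

Let $a_i$ be the sequence of $i-1$ ones followed by zeros, and let $b_i$ be the $i$-th unit vector. For $i<j$, the triple $(a_i,a_j,\mathbf1)$ has shape $(i,j)$, and $(\mathbf0,b_j,b_i)$ has shape $(j,i)$. Thus $G^+$ and $G^-$ are induced subgraphs of the links of $\mathbf1$ and $\mathbf0$, so they have VC-dimension at most $d$. Nguyen, Scott, and Seymour \cite{NSS} proved that every such graph on $D$ vertices has a homogeneous set of size at least $D^c$, where $c=c(d)>0$. Applying this twice, we find $k$ levels that are homogeneous in both graphs. A subtree with these levels is a homogeneous set of size $2^k$, or induces $\Gamma_k$ or its complement.

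If $\cC$ contains $\Gamma_k$ or its complement for every $k$, then $R_\cC(n)>2^{n-2}$. Otherwise, it contains neither for all large $k$, and $R_\cC(2^k)\leq2^{k^C}$.
\end{proof}

We finish this section by showing that the step-up in Theorem \ref{thm:main} cannot in general have polynomial size. Write $x\wedge y$ for the longest common prefix of $x$ and $y$, and $|u|$ for the length of $u$.

\begin{claim}\label{claim:sharp}
For every $L\geq 2$, there is a semi-linear $4$-coloring of bounded complexity of the $4$-tuples of $2^L$ points in which every step-up has depth $O(\sqrt L\log L)$.
\end{claim}

\begin{proof}
For a binary sequence $u$ with $|u|<L$, let $\nu(u)=\sum_iu(i)2^{i-1}$. Order these sequences by $<_*$, comparing first $|u|$ and then $\nu(u)$. Color $x_1\prec\dots\prec x_4$ in $\{0,1\}^L$ according to whether $\delta(x_1,x_2)<\delta(x_2,x_3)$, and whether $x_1\wedge x_2<_*x_3\wedge x_4$. If $\theta>0$ is small, then under the map $x\mapsto\sum_\ell x(\ell)\theta^\ell(1-2^{-L-1}\nu(x|_{\ell-1}))$, both conditions become comparisons of differences.

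Let $\psi$ embed a step-up. After discarding its second half, we may assume that the shape of a triple $x\prec y\prec z$ determines whether $\delta(\psi x,\psi y)<\delta(\psi y,\psi z)$. Let $g=\lceil\log L\rceil+2$ and $j\geq i+g$. There are $x_1\prec y_1\prec\dots\prec x_{L+1}\prec y_{L+1}\prec z$ such that each $(x_a,y_a,z)$ has shape $(j,i)$. If this shape had $\delta(\psi x,\psi y)<\delta(\psi y,\psi z)$, then the $L+1$ numbers $\delta(\psi x_a,\psi z)\in[L]$ would be strictly increasing, which is impossible. The shape $(i,j)$ is symmetric. Hence, after passing to a subtree whose levels are $g$ apart, $\psi x\wedge\psi y$ depends only on $s=x\wedge y$. Call it $u_s$, and note that $u_{s0}$ and $u_{s1}$ extend $u_s0$ and $u_s1$.

Let $D$ be the depth of this subtree, and let $g\leq j<D$. For $s\prec s'$ of length $j$, the order of $u_s$ and $u_{s'}$ depends only on $\delta(s,s')$. So for $|s|=j-1$, the siblings $u_{s0}$ and $u_{s1}$ are consecutive in $<_*$ among these $2^j$ sequences. Group sequences by their length and their last $j-g$ entries. There are at most $L2^{j-g}\leq2^{j-2}$ groups, and they are intervals of $<_*$. Thus at least half of the $2^{j-1}$ pairs of siblings lie within a group, and for such a pair $|u_{s0}|=|u_{s1}|>|u_s|+j-g$. Averaging the lengths gives $L\geq\sum_{j=g}^{D-1}(j-g)/2$, so $D=O(\sqrt L)$.
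\end{proof}

\section{Semi-linear hypergraphs}\label{sect:linear}

In this section, we prove Theorem \ref{thm:universal}. We first encode an arbitrary $k$-uniform hypergraph $G$ on $[D]$ by $2^D$ real numbers, in such a way that one linear function, evaluated on a subtree of depth $k$, tells whether its levels form an edge of $G$. The description $\Lambda$ will be designed so that the independence number of the resulting hypergraph is essentially the \emph{number} of homogeneous sets of $G$. For the upper bound, we use Theorem \ref{thm:tree} to show that no sequence of real numbers does much better than these encodings.

\subsection{Encoding a hypergraph}

For real numbers $(y_s)_{s\in\{0,1\}^k}$, define the alternating sum
$$\Delta(y)=\sum_{s\in\{0,1\}^k}(-1)^{k-s(1)-\dots-s(k)}\,y_s.$$
Sums of this kind also appear in \cite{AT}, and the use of powers of a small parameter follows \cite{CFPSS,EMRS,JT}.

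\begin{lemma}\label{lemma:encode}
Let $k\geq1$ and $\sigma:\binom{[D]}k\to\{-1,1\}$. There exists $g:\{0,1\}^D\to\mathbb R$ such that $\sigma(I)\Delta(g\circ\phi)>0$ for every subtree $\phi$ of depth $k$ with level set $I$. If $k\geq2$, we can also ensure that for some $0<\theta<1/10$ and all $x\prec y$,
\begin{equation}\label{eq:gaps}
0.9\,\theta^{\delta(x,y)}\leq g(y)-g(x)\leq1.1\,\theta^{\delta(x,y)}.
\end{equation}
\end{lemma}

\begin{proof}
For $k=1$, take $g(x)=\sum_\ell\sigma(\{\ell\})3^{-\ell}x(\ell)$. Let $k\geq2$. For $\ell\in[D]$, let $g_\ell:\{0,1\}^{\ell-1}\to\mathbb R$ be given by induction for the function $I\mapsto\sigma(I\cup\{\ell\})$ on $\binom{[\ell-1]}{k-1}$, scaled so that $|g_\ell|\leq1/20$. Define
$$g(x)=\sum_{\ell=1}^Dx(\ell)\,\theta^\ell\big(1+g_\ell(x|_{\ell-1})\big).$$
If $x\prec y$ and $\delta(x,y)=\ell$, then $g(y)-g(x)=\theta^\ell(1+g_\ell(x\wedge y)+O(\theta))$. This gives (\ref{eq:gaps}) for small $\theta$.

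Let $\phi$ be a subtree of depth $k$ with level set $I$, and let $\ell=\max I$. For $s\in\{0,1\}^{k-1}$, put $u(s)=\phi(s0)\wedge\phi(s1)$. Then $u$ is a subtree of $\{0,1\}^{\ell-1}$ with level set $I\setminus\{\ell\}$. Pairing $\phi(s0)$ with $\phi(s1)$, and noting that the constant terms cancel as $k\geq2$, we get
$$\Delta(g\circ\phi)=\theta^\ell\big(\Delta(g_\ell\circ u)+O(\theta)\big).$$
For small $\theta$, this has sign $\sigma(I)$ for each of the finitely many $\phi$.
\end{proof}

\subsection{Synchronizing levels}

Lemma \ref{lemma:levels} is of little use if a set branches at very many different levels. The next lemma covers this case, as its bound does not depend on $L$.

\begin{lemma}\label{lemma:sync}
There is an absolute constant $C$ such that for all $M,K\geq2$, every $S\subset\{0,1\}^L$ with $|S|\geq2^{(MK)^C}$ contains either a subtree of depth $K$, or a set of size $2^M$ with no subtree of depth $2$.
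\end{lemma}

\begin{proof}
Let $n=2^M$. For $x\in S$, consider the coordinates $\delta(x,y)$ with $y\in S\setminus\{x\}$. Suppose that there are $n$ such coordinates, and choose one $y$ for each of them. No two disjoint pairs of the chosen elements have the same value of $\delta$, so they contain no subtree of depth $2$, and we are done.

Otherwise, code each $x\in S$ by its entries at these coordinates, padded with zeros to length $n$. The coding preserves the order, and the longest common prefix of the codes of $x$ and $y$ determines $x\wedge y$. By Lemma \ref{lemma:levels}(a), the codes contain a subtree of depth $L'$ whenever $|S|>(n+1)^{L'}$. So for $L'=(MK)^{C'}$, with $C'$ a large constant, we get an order-preserving map $\psi:\{0,1\}^{L'}\to S$ such that $\delta(\psi s,\psi s')=\lambda(s\wedge s')$ for some function $\lambda$ that increases strictly along branches.

Color $(s_1,\dots,s_4)$ according to whether $\delta(\psi s_1,\psi s_2)=\delta(\psi s_3,\psi s_4)$, with $\delta(x,x)=\infty$. This coloring is semi-linear under the map $x\mapsto\sum_\ell x(\ell)100^{-\ell}$, so its VC-dimension is bounded by an absolute constant. By Theorem \ref{thm:tree}, we may assume that it is a step-up and that $L'=MK$.

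For $i<\min\{j,j'\}$, say that $j$ and $j'$ \emph{match over $i$} if equality holds for the shape $(j,i,j')$. This means that $\lambda(u)=\lambda(u')$ whenever $|u|=j-1$, $|u'|=j'-1$, and $u,u'$ extend $z0,z1$ for some $z$ of length $i-1$. In that case, $\lambda$ takes a single value on all such $u$ extending a given $z0$. Hence, $j$ matches itself over every $i'$ with $i<i'<j$. The analogous statement holds for $j'$.

Divide $[MK]$ into $M$ consecutive intervals of length $K$. Suppose that for one of these intervals $B$, every $j\in B$ takes part in a match over some $i<\min B$. Then every $j\in B$ matches itself over all smaller elements of $B$, so $\psi$ maps a subtree with level set $B$ to a subtree of depth $K$.

Otherwise, choose from each interval an element that takes part in no match over any element of an earlier interval. Take a subtree with these $M$ levels. Any two of its branching nodes have different values of $\lambda$, so its image under $\psi$ contains no subtree of depth $2$.
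\end{proof}

\subsection{The description}

Two positive numbers are \emph{comparable} if the larger is less than twice the smaller. A sequence of real numbers is \emph{tree-like} if it is strictly increasing, and the following hold.
\begin{enumerate}
\item Any two of its positive differences are comparable, or the larger is more than $8$ times the smaller.
\item If $x<y<z$ are terms, then $y-x$ and $z-y$ are not comparable.
\end{enumerate}
A sequence is tree-like if all its subsequences with at most four terms are.

In a tree-like sequence, comparability is an equivalence relation on the differences, and its classes are intervals. Number the classes $1,\dots,L$ in decreasing order, and for $x<y$ let $\lambda(x,y)$ be the class of $y-x$. For $x<y<z$, the numbers $\lambda(x,y)$ and $\lambda(y,z)$ are distinct, and $\lambda(x,z)$ is the smaller of them. Assign to each term $x$ the binary sequence whose $\ell$-th entry is $1$ exactly if $\lambda(y,x)=\ell$ for some $y<x$. By the preceding property, this identifies the terms with a subset of $\{0,1\}^L$, preserving the order and turning $\lambda$ into $\delta$.

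A \emph{$j$-tree} is a tree-like sequence $Y=(y_s)_{s\in\{0,1\}^j}$ in which two differences $|y_s-y_{s'}|$ and $|y_u-y_{u'}|$ are comparable exactly if $\delta(s,s')=\delta(u,u')$. Under the above identification, the $j$-trees in a tree-like sequence are its subtrees of depth $j$. For $I\subset[j]$, let $Y_I$ be the $|I|$-tree formed by the terms $y_s$ with $s$ supported on $I$. The \emph{trace} of $Y$ is the $k$-uniform hypergraph on $[j]$ whose edges are the sets $I$ with $\Delta(Y_I)>0$.

Let $h\geq k+1$ be such that each forbidden subhypergraph of $\cG$ has at most $h$ vertices, and put $r=2^{h+1}$.

\begin{definition}
A \emph{violation} is either a sequence of at most four terms that is not tree-like, or an $h$-tree whose trace is not in $\cG$. An \emph{obstacle} is a $(k+1)$-tree whose trace is neither complete nor empty. In the description $\Lambda$, a sequence of $r$ real numbers is an edge if it contains a violation as a subsequence, or if its first $2^{k+1}$ terms form an obstacle.
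\end{definition}

All these conditions are decided by the signs of finitely many linear functions, which depend only on $\cG$.

\begin{lemma}\label{lemma:cliques}
Let $H$ be the hypergraph with description $\Lambda$ on a sequence of more than $r$ real numbers.
\begin{enumerate}
\item[(a)] If the sequence has no violation, then $H$ has no clique of size $r+1$.
\item[(b)] If $H$ has no clique of size $r+1$, then all violations can be destroyed by deleting at most $2^h$ terms.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that there is no violation and $x_1,\dots,x_{r+1}$ is a clique. Then obstacles start at both $x_1$ and $x_2$ in this list. The first implies $x_3-x_2>x_4-x_3$, and the second implies the opposite. This proves (a).

A violation has at most $2^h=r/2$ terms. If there are two disjoint violations, then any $r+1$ terms containing both form a clique, since deleting one term leaves one of them intact. So in (b), it is enough to delete the terms of a single violation.
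\end{proof}

\subsection{Proof of Theorem \ref{thm:universal}}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
First, suppose that $D\leq R_\cG(m)$. Let $G\in\cG$ have vertex set $[D-1]$ and no homogeneous set of size $m$. Apply Lemma \ref{lemma:encode} with $\sigma=1$ on the edges of $G$ and $\sigma=-1$ on the non-edges, and let $H$ be the hypergraph with description $\Lambda$ on the $2^{D-1}$ numbers $g(x)$. By (\ref{eq:gaps}), they form a tree-like sequence with $\lambda=\delta$. The trace of a subtree is the subhypergraph of $G$ induced on its levels. Thus there is no violation, and $H$ has no clique of size $r+1$ by Lemma \ref{lemma:cliques}(a).

Take an independent set of $H$, and let $S$ be obtained by removing its last $r$ elements. Then $S$ contains no obstacle. Hence, for every $I\in\cL(S)$, all $(k+1)$-element subsets of $I$ are homogeneous in $G$. It follows that $I$ itself is homogeneous, so $|I|<m$. By Lemma \ref{lemma:levels}(a), $|S|\leq D^{m-1}$. As $D^{m-1}+r<D^m$ for large $m$, we get $R_r^\Lambda(r+1,D^m)>2^{D-1}$.

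\medskip

Now suppose that $D\geq R_\cG(m)$, and consider a sequence of at least $2^{D^C}$ real numbers whose hypergraph has no clique of size $r+1$. By Lemma \ref{lemma:cliques}(b), after deleting a bounded number of terms we may assume that there is no violation. The sequence is then tree-like, and we view it as a subset of $\{0,1\}^L$. It suffices to find $D^m$ terms with no obstacle, as these form an independent set.

Apply Lemma \ref{lemma:sync} with $M=D^2$ and $K=D^{C'}$, where $C'$ is large with respect to $k$, and $C$ is large with respect to $C'$. A set with no subtree of depth $2$ has no obstacle, and $2^{D^2}\geq D^m$. So we may assume that there is a subtree of depth $K$. Color its $2^k$-tuples according to whether $\Delta$ is positive. This coloring is given by one linear inequality, so it has bounded VC-dimension. By Theorem \ref{thm:tree}, it is a step-up on some subtree $Y$ of depth $D^2$, which we identify with $\{0,1\}^{D^2}$.

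All subtrees of depth $k$ with the same level set have the same shape. Therefore, if $G$ is the trace of $Y$, then the trace of every subtree of $Y$ is the subhypergraph of $G$ induced on its levels. Since there is no violation, $G\in\cG$. Thus every $D$ vertices of $G$ contain a homogeneous set of size $m$, and by double counting, $G$ has at least
$$\binom{D^2}m\Big/\binom Dm\geq D^m$$
homogeneous sets. Consider the elements of $Y$ indexed by the characteristic vectors of all homogeneous sets of $G$. By Lemma \ref{lemma:levels}(b), every subtree among them has a homogeneous level set. So they contain no obstacle, which finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Let $\cG$ be the class of $3$-uniform hypergraphs containing no copy of a fixed hypergraph $F$. For large $m$, $R_\cG(m)$ is the Ramsey number of $F$ against an independent set of size $m$. By \cite{CFGHMSV}, some $F$ has $R_\cG(m)=2^{\Theta(\log^2m)}$. If $F$ consists of three edges on four vertices, then $R_\cG(m)=2^{\Theta(m\log m)}$ by a theorem of Fox and He \cite{FH}.

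In each case, apply Theorem \ref{thm:universal} with $D$ equal to the lower and to the upper bound on $R_\cG(m)$. For $n=D^m$, we have $\log n=m\log D$, and the theorem bounds $W(n)$ from below and from above, respectively, by a constant multiple of $\log D$. This gives (a) and (b) for these $n$, and the other values follow by monotonicity.

For (c), let $\cG$ be the class of all $3$-uniform hypergraphs. If $R_3(m)\leq2^{m^a}$ for all large $m$, then taking $D=\lceil 2^{m^a}\rceil$ gives $W(n)=O((\log n)^{a/(a+1)})$. Conversely, if $W(n)\leq(\log n)^{1-\eps}$ for all large $n$, then taking $D=R_3(m)$ gives $\log(D-1)\leq(m\log D)^{1-\eps}$. Hence $\log D\leq m^{O(1)}$.
\end{proof}

\section{Concluding remarks}\label{sect:remarks}

\begin{itemize}
\item The exponent $C(r)$ in Theorem \ref{thm:main} does not depend on the VC-dimension, but we made no attempt to optimize it. Claim \ref{claim:sharp} shows that $C(4)\geq2$. Its construction compares two disjoint pairs, so it says nothing about triples.

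\begin{problem}
Does every $3$-uniform hypergraph of bounded VC-dimension on $N$ vertices contain an induced step-up of depth $\Omega(\log N)$?
\end{problem}

\item By Theorem \ref{thm:triples}, a ternary description has exponential Ramsey function exactly if it realizes $\Gamma_k$ or its complement for every $k$. In view of the decidability results of \cite{BM}, it would be interesting to test this condition algorithmically.

\item We have not classified the functions $R_r^\Lambda(s,n)$ for $r\geq4$. By Theorem \ref{thm:universal}, a classification that determines $\log\log R_r^\Lambda(s,n)$ up to a constant factor would have to account for every function $R_\cG$, including $R_3(m)$. The possible growth rates of the functions $R_\cG$ are themselves an active topic \cite{CFGHMSV,CHNP}. A much coarser question remains: Corollary \ref{cor:examples} gives growth rates between quasi-polynomial and exponential, but none of them is halfway.

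\begin{problem}
Is there a description $\Lambda$ and an integer $s$ such that $f(n)=R_r^\Lambda(s,n)$ satisfies $f(f(n))=2^{n^{\Theta(1)}}$?
\end{problem}
\end{itemize}

\end{document}
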